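\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{itheorem}[theorem]{Informal Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\col}{\mathrm{col}}

\title{Isolating Gaussians by Leave-One-Out:\\
Smoothed Learning of General Mixtures in Polylogarithmic Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of learning a mixture of $k$ Gaussians in $\R^n$, with unknown and unrelated covariance matrices, whose parameters have been slightly perturbed. Ge, Huang and Kakade gave a polynomial time algorithm for $n\ge Ck^2$. They conjectured that higher moments could reduce the dimension to $k^{1+\epsilon}$, or even to $k^{\epsilon}$.

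We prove the stronger form of the conjecture. In fact, for inverse polynomial perturbations, dimension $C\log^6 k$ suffices for polynomial time learning in their model, and also when only the covariances are perturbed. When only the means are perturbed and the covariances are worst-case, dimension $(\log k)^{1+\epsilon}$ suffices. This last exponent is optimal: in dimension $(\log k)^{1+o(1)}$, polynomially many samples can be too few.

The proof adapts a recent leave-one-out argument for lifts of smoothed matrices. It shows that each component can be isolated by a polynomial of low degree. The algorithm then finds the components as common eigenvectors of the solutions of one linear system in the moments.
\end{abstract}

\section{Introduction}

Estimating the parameters of a Gaussian mixture from samples is one of the oldest problems in statistics, and a standard test for algebraic methods in learning. For any fixed number $k$ of components it can be solved in polynomial time \cite{MV10,BS10}. When $k$ grows, the worst case is intractable. Exponentially many samples may be necessary \cite{MV10}, and statistical query algorithms need $n^{\Omega(k)}$ time even on some instances that are statistically easy \cite{DKS17}.

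The hard instances are built from delicate cancellations among the moments. This suggests asking, in the spirit of smoothed analysis \cite{ST04}: \emph{does a small random perturbation of the parameters make every mixture easy to learn?}

For restricted covariances the answer is known to be yes. Spherical mixtures with $k\le n$ independent means are learnable \cite{HK13,GVX14}. With perturbed means one can handle $k=n^C$ components for any constant $C$, provided the covariances are diagonal \cite{BCMV14}, or equal and known \cite{ABGRV14}. These algorithms extract from the data a tensor of rank $k$. General covariances obstruct this, because every moment contains cross terms from all pairings of its indices.

Ge, Huang and Kakade \cite{GHK15} handled general covariances using moments of order six, under the assumption $n\ge Ck^2$. They conjectured that higher moments should allow $n\ge k^{1+\epsilon}$, and possibly a positive answer to the following.

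\begin{question}\label{q:main}
Fix $\epsilon>0$. Can a smoothed mixture of $k$ general Gaussians in dimension $n\ge k^{\epsilon}$ be learned with polynomial time and sample complexity?
\end{question}

Later work approached the zero-mean case through sums of powers of quadratic forms. Garg, Kayal and Saha \cite{GKS20} recover polynomially many non-degenerate components from \emph{exact} moments. Bafna, Hsieh, Kothari and Xu \cite{BHKX22} tolerate inverse polynomial error when the components are fully random, but only exponentially small error when they are smoothed. Chandra, Garg, Kayal, Mittal and Sinha \cite{CGKMS24} give a robust framework whose application to mixtures rests on conjectured singular value bounds. A smoothed guarantee for sums of cubes of quadratics was announced in the first version of \cite{BEGSSV}, and is withdrawn in the corrected version. To our knowledge, $k=O(\sqrt n)$ has remained the largest range with an unconditional polynomial guarantee for general smoothed mixtures.

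We answer Question~\ref{q:main} affirmatively. The argument has two parts.
\begin{itemize}
\item We show that the components of a smoothed mixture can be isolated by polynomials of degree $O(1+\log k/\log n)$. The key step comes from the work of Bhaskara, Evert, Guo, Sinha, Srinivas and Vijayaraghavan \cite{BEGSSV} on lifts of smoothed matrices.
\item We give an algorithm that learns every mixture admitting such polynomials. It needs no other non-degeneracy assumption.
\end{itemize}

\subsection{Our Results -- Isolating Polynomials and How to Use Them}

Split the coordinates into a small set $U$ and its complement $Y$. Call a polynomial $\varphi$ in the $Y$-coordinates \emph{isolating} for component $i$ if reweighting the samples by $\varphi$ turns the law of the $U$-coordinates into exactly that of component $i$. The weights may be negative.

\begin{itheorem}
With high probability, every component of a $\rho$-smoothed mixture has an isolating polynomial of degree $O(\kappa)$ with coefficients at most $(n/\rho)^{O(\kappa)}$, where $\kappa=1+\log k/\log n$. (See Theorem~\ref{thm:iso}.)
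\end{itheorem}

These polynomials depend on the unknown parameters. Our algorithm uses only their existence, together with that of a second, similar family.

\begin{itheorem}
A mixture whose components can be isolated in degree $d$, with coefficients at most $K$, can be learned in time polynomial in $n^d$, $K$, and the inverses of the smallest weight and the target error. (See Theorem~\ref{thm:alg}.)
\end{itheorem}

\subsection{Applications}

Since $n^\kappa=nk$, the two results combine to give a polynomial bound even when $k$ is much larger than any power of $n$.

\begin{itheorem}
For $\rho\ge n^{-O(1)}$, a $\rho$-smoothed mixture of $k$ general Gaussians is learnable in polynomial time in each of the following cases. (See Theorem~\ref{thm:main}.)
\begin{enumerate}
\item The means are perturbed, the covariances are arbitrary, and $n\ge(\log k)^{1+\epsilon}$.
\item Each component has a perturbed mean or a perturbed covariance, and $n\ge C\log^6k$.
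\end{enumerate}
\end{itheorem}

The second case contains the model of \cite{GHK15} and its zero-mean variant. In the first case the covariances may be singular, equal, or arbitrarily close to one another. The dimension bound in that case cannot be improved to $(\log k)^{1+o(1)}$, even for identity covariances and unlimited computation (Theorem~\ref{thm:lower}).

Our algorithm uses moments of several orders. It does not address the decomposition of a single sum of cubes, which \cite{BEGSSV} leaves open.

\section{Proof Overview and Techniques}

Let $F(u,y)$ be the moment generating function of the mixture, with $u\in\R^U$, $y\in\R^Y$ and $|U|=\ell$. Let $f_j(u)$ be the generating function of component $j$ on $U$. Differentiating $r$ times in $y$ and setting $y=0$ gives a tensor-valued series
\[
\sum_j w_j\,M_j(u)\,f_j(u),\qquad
M_j(u)=\E\big(\mu_j^Y+\Sigma_j^{YU}u+Z_j\big)^{\otimes r},\quad Z_j\sim\cN(0,\Sigma_j^{YY}).
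\]
Each $M_j$ is a polynomial of degree at most $r$ in $u$. Differentiating and then restricting in this way also underlies \cite{GHK15,GKS20,BHKX22}.

\paragraph{Challenge with existing approaches.}
Those algorithms need to recover the span of the relevant coefficients of the $M_j$, and hence need all these coefficients to be robustly independent. The resulting matrices have highly dependent entries. If the covariances are worst-case, independence is false, since $\Sigma_j^{YU}$ can have singular values of every size.

\paragraph{Enlarging the subspace.}
We ask for less. To isolate component $i$, it is enough that the single tensor $M_i(0)$ be far from the span of all the other coefficients. The other components contribute about $k\ell^r$ tensors in a space of dimension about $n^r$, and they are independent of component $i$. The difficulty lies in the nonconstant coefficients of $M_i$, which involve the same perturbation as $M_i(0)$.

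The proof of \cite[Theorem 5.1]{BEGSSV}, building on \cite{MSS16,BCPV19}, meets such a dependence by keeping one tensor mode restricted and freeing all the others. The same move works here. Every nonconstant coefficient of $M_i$ lies in
\[
\mathrm{Sym}\big(\col(\Sigma_i^{YU})\otimes\R^Y\otimes\dots\otimes\R^Y\big),
\]
which involves neither $\mu_i$ nor $\Sigma_i^{YY}$. Its orthogonal complement consists of the polynomials that are constant along $\col(\Sigma_i^{YU})$. There are still many of these, so anti-concentration applies.

\paragraph{From isolation to an algorithm.}
The series $f_i$ is determined up to scale by the equations $(\partial_a-\mu_{i,a}-(\Sigma_i^{UU}u)_a)f_i=0$. Suppose a linear map $E$ commutes with $\partial_a$ and with multiplication by $u_a$ on all the series that we observe. By isolation, $f_i$ lies in the span of those series. So $Ef_i$ satisfies the same equations and is a multiple of $f_i$. Conversely, the projection onto the polynomial multiples of one $f_i$ is such a map. We can therefore compute these maps by solving a linear system, and then diagonalize them.

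Differential operators that annihilate a component were used by Liu and Moitra \cite{LM21} to prove robust identifiability. Decomposing a space through an algebra of commuting maps is a theme of \cite{GKS20,CGKMS24}. Here we never have to determine the dimension of the space of observed series, or of the space of solutions. This is why intermediate singular values cause no harm.

\section{Preliminaries}

A mixture has weights $w_i$, means $\mu_i\in\R^n$ and covariances $\Sigma_i$, for $i\in[k]$. We call it \emph{$w$-normalized} if every $w_i\ge w$, every $\Sigma_i\succeq0$, and all entries of the $\mu_i$ and $\Sigma_i$ lie in $[-1,1]$. To \emph{learn it to error $\epsilon$} means to estimate every weight and every entry within $\epsilon$, up to one common relabeling of the components. Algorithms use real arithmetic. Throughout, $\kappa=1+\log k/\log n$.

\paragraph{Smoothing models.} Let $0<\rho\le1$. In both models the weights are arbitrary.
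\begin{itemize}
\item[(M)] \emph{Mean smoothing.} The $\Sigma_i$ and vectors $\bar\mu_i$ are fixed, with entries in $[-1,1]$. The means $\mu_i\sim\cN(\bar\mu_i,\rho^2I)$ are independent.
\item[(E)] \emph{Entrywise smoothing.} The coordinates of all the means and the above-diagonal entries of all the covariances are independent random variables, possibly constant. For each $i$, either all coordinates of $\mu_i$ or all above-diagonal entries of $\Sigma_i$ have densities bounded by $1/\rho$. An adversary chooses the diagonal entries after seeing everything else.
\end{itemize}
The model of \cite{GHK15} adds $\cN(0,\rho^2)$ noise to the means and the off-diagonal entries, and lets the adversary reset the diagonal. It is a special case of (E).

\paragraph{Polynomials.}
We write $|p|_1$ for the sum of the absolute values of the coefficients of $p$, and $\|\cdot\|$ for Euclidean and operator norms. The truncation of a power series $g$ to degree at most $D$ is $[g]_D$.

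For a symmetric matrix $\Sigma$, let $H_\Sigma=\exp(\frac12\sum_{a,b}\Sigma_{ab}\partial_a\partial_b)$. On polynomials this is a finite sum. It commutes with derivatives and translations, and its inverse is $H_{-\Sigma}$. For $J\subseteq[n]$ and a polynomial $\varphi$ on $\R^J$, put
\[
\varphi^{(j)}(x)=\big(H_{\Sigma_j^{JJ}}\varphi\big)(\mu_j^J+x).
\]
If $X\sim\cN(\mu_j,\Sigma_j)$, this equals $\E\,\varphi(X^J+x)$. Two observations will be used repeatedly.
\begin{itemize}
\item If $\varphi$ is constant along a subspace, then so is $\varphi^{(j)}$.
\item If $\varphi$ is multilinear, then $\varphi^{(j)}$ does not involve the diagonal of $\Sigma_j$.
\end{itemize}

\paragraph{Generating functions.}
Fix $\ell<n$, let $U=[\ell]$ and $Y=[n]\setminus U$, and write $x=(u,y)$. Define
\[
F(x)=\sum_jw_j\,e^{\langle\mu_j,x\rangle+\frac12x^\top\Sigma_jx},
\qquad
f_j(u)=e^{\langle\mu_j^U,u\rangle+\frac12u^\top\Sigma_j^{UU}u}.
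\]
The derivatives of $F$ at $0$ are the moments of the mixture. For polynomials $\varphi$ on $\R^Y$ and $\chi$ on $\R^U$, and any multi-index $\nu$,
\begin{align}
\varphi(\partial_y)F\big|_{y=0}&=\sum_jw_j\,\varphi^{(j)}(\Sigma_j^{YU}u)\,f_j(u),\label{eq:restrict}\\
\big(\chi(\partial_u)(u^\nu f_j)\big)(0)&=\partial^\nu\chi^{(j)}(0).\label{eq:pair}
\end{align}
For \eqref{eq:restrict}, note that the $j$th exponential in $F$ is $f_j(u)$ times the generating function in $y$ of $\cN(\mu_j^Y+\Sigma_j^{YU}u,\Sigma_j^{YY})$. For \eqref{eq:pair}, write $u^\nu f_j=\E\,\partial_X^\nu e^{\langle u,X\rangle}$ with $X\sim\cN(\mu_j^U,\Sigma_j^{UU})$.

\section{Isolating Polynomials for Smoothed Mixtures}

\begin{definition}\label{def:iso}
Let $r,s,K\ge1$ with $r+s\le n$. The parameters are \emph{$(\ell,r,s,K)$-isolable} if for each $i$ there are polynomials $\varphi_i$ on $\R^Y$ and $\chi_i$ on $\R^U$, of degrees at most $r$ and $s$, such that $|\varphi_i|_1,|\chi_i|_1\le K$ and:
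\begin{itemize}
\item[(I1)] $\varphi_i^{(j)}(\Sigma_j^{YU}u)=\delta_{ij}$ for all $j$ and all $u\in\R^U$;
\item[(I2)] $\chi_i^{(i)}(0)=1$, and $\partial^\nu\chi_i^{(j)}(0)=0$ for all $j\ne i$ and $|\nu|\le3(r+1)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:iso}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] The model is (M), $\gamma\in(0,1)$ is a constant, $n\ge n_0(\gamma)$, and $\log k\le n^{1-\gamma}$.
\item[(b)] The model is (E), and $n\ge C_0\log^6(2k)$ for a sufficiently large absolute constant $C_0$.
\end{enumerate}
Then there are explicit $\ell,r,s$ with $r,s=O(\kappa)$ such that, with probability at least $1-1/n$, the parameters are $(\ell,r,s,(n/\rho)^{O(\kappa)})$-isolable. In case (a) the implied constants depend on $\gamma$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:iso} for mean smoothing}

In the next lemma, requiring $\varphi$ to be constant along $\cD$ is the dual form of enlarging the subspace.

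\begin{lemma}\label{lem:mean}
In model (M), fix $i$, a set $J\subseteq[n]$, and a subspace $\cD\subseteq\R^J$ of codimension at least $p$. Let $1\le q\le p/2$. Fix at most $M$ linear functionals on the polynomials on $\R^J$, where $M\ge1$, and put $\Theta=4^{-q}\binom{\lceil p/2\rceil}{q}$.

With probability at least $1-e^{-p/50}-2M/\Theta$ over $\mu_i$, there is a polynomial $\varphi$ of degree at most $q$ that is annihilated by the functionals, is constant along $\cD$, and satisfies
\[
\varphi^{(i)}(0)=1,\qquad|\varphi|_1\le(n/\rho)^{O(q)}.
\]
\end{lemma}

\begin{proof}
We may assume $\Theta\ge2M$. Choose orthonormal vectors $v_1,\dots,v_p\in\R^J$ orthogonal to $\cD$. The variables $\xi_a=\langle v_a,\mu_i^J-\bar\mu_i^J\rangle/\rho$ are independent standard Gaussians. For $S\subseteq[p]$ with $|S|=q$, define
\[
\varphi_S=H_{-\Sigma_i^{JJ}}\Big(\prod_{a\in S}\frac{\langle v_a,x-\bar\mu_i^J\rangle}{\rho}\Big).
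\]
This polynomial is deterministic and constant along $\cD$, and $\varphi_S^{(i)}(0)=\zeta_S:=\prod_{a\in S}\xi_a$. Each linear factor has $|\cdot|_1\le2\sqrt n/\rho$. The exponent of $H_{-\Sigma_i^{JJ}}$ multiplies $|\cdot|_1$ by at most $q^2$, and is applied at most $q/2$ times. Hence $|\varphi_S|_1\le(n/\rho)^{O(q)}$.

Let $W$ be the space of vectors $c=(c_S)$ such that the functionals annihilate $\sum_Sc_S\varphi_S$. It is deterministic and has codimension at most $M$. Since $\E\,\zeta\zeta^\top=I$, Markov's inequality gives $\|\Pi_{W^\perp}\zeta\|^2\le\Theta/2$ except with probability $2M/\Theta$.

We have $\Pr[|\xi_a|\ge1/2]>0.6$. By Hoeffding's inequality, at least half of the $\xi_a$ satisfy $|\xi_a|\ge1/2$, except with probability $e^{-p/50}$. In that case $\|\zeta\|^2\ge\Theta$.

When both events hold, $\|\Pi_W\zeta\|^2\ge\Theta/2\ge1$. The vector $c=\Pi_W\zeta/\|\Pi_W\zeta\|^2$ lies in $W$, has norm at most $1$, and satisfies $\langle c,\zeta\rangle=1$. Take $\varphi=\sum_Sc_S\varphi_S$.
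\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}(a)]
Set
\[
\ell=\lceil n^{1-\gamma/2}\rceil,\qquad r=\lceil9\kappa/\gamma\rceil,\qquad s=\lceil21r/\gamma\rceil.
\]
Then $r,s=O_\gamma(n^{1-\gamma})$. All inequalities below hold for $n\ge n_0(\gamma)$. Fix $i$ and condition on the other means.

For (I1), apply Lemma~\ref{lem:mean} with $J=Y$, $\cD=\col(\Sigma_i^{YU})$, $p=n-2\ell$ and $q=r$. The functionals are the coefficients of the polynomials $\varphi^{(j)}(\Sigma_j^{YU}u)$ for $j\ne i$. On polynomials of degree at most $r$ there are at most $M=k\binom{\ell+r}{r}$ of them, and
\[
\frac{\Theta}{M}\ge\frac1k\Big(\frac{p/2-r}{4(\ell+r)}\Big)^r\ge\frac{n^{\gamma r/3}}{k}\ge\frac{n^{3\kappa}}{k}=n^3k^2.
\]
The resulting $\varphi$ is constant along $\cD$, so $\varphi^{(i)}(\Sigma_i^{YU}u)=\varphi^{(i)}(0)=1$ for every $u$.

For (I2), apply the lemma with $J=U$, $\cD=\{0\}$, $p=\ell$, $q=s$, and the functionals $\chi\mapsto\partial^\nu\chi^{(j)}(0)$ listed in (I2). We may take $M=kn^{6r}$. Also $\Theta\ge(\ell/8s)^s\ge n^{\gamma s/3}\ge n^{7r}$, so again $\Theta/M\ge n^3k^2$.

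A union bound over $i$ gives failure probability at most $2ke^{-\ell/50}+4/n^3\le1/n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:iso} for entrywise smoothing}

Here we use multilinear polynomials, which do not see the adversary's diagonal entries. We amplify the success probability by trying disjoint blocks of coordinates.

\begin{lemma}\label{lem:block}
In model (E), fix $i$ and $J\subseteq[n]$. Let $\varphi$ be a fixed homogeneous multilinear polynomial on $\R^J$ of even degree $q\ge2$, whose largest coefficient has absolute value $1$. Condition on all the independent variables except those of $\mu_i^J$, if the mean of component $i$ is smoothed, or those of $\Sigma_i^{JJ}$ otherwise. Then $|\varphi^{(i)}(0)|\ge(\rho/4q)^q$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Write $\varphi=\sum_Sc_S\prod_{a\in S}x_a$. Expanding $H_{\Sigma_i^{JJ}}$ gives
\[
\varphi^{(i)}(0)=\sum_Sc_S\sum_{\pi}\ \prod_{\{a,b\}\in\pi}\Sigma_{i,ab}\prod_{a\in S\text{ unmatched by }\pi}\mu_{i,a},
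\]
where $\pi$ ranges over the partial matchings of $S$. As a polynomial in $\mu_i^J$, this is multilinear of degree $q$, and $\prod_{a\in S}\mu_{i,a}$ has coefficient $c_S$. As a polynomial in the above-diagonal entries of $\Sigma_i^{JJ}$, it is multilinear of degree $q/2$, and each perfect matching of $S$ has coefficient $c_S$. In either case apply Lemma~\ref{lem:multi} with $\eta=\rho/4q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}(b)]
Let $b=\lfloor(n/2)^{1/6}\rfloor$ and $\ell=b^3$. For large $C_0$ we have $b\ge24\log_2(2k)$. Let $r\ge2$ be the least even integer with $b^r\ge k$, and put $s=8(r+1)$. Then $r,s=O(\kappa)$ and $s\le b$.

Divide $U$ into $b$ blocks of size $b^2$, and choose $b$ disjoint blocks of size $b^5$ in $Y$. Fix $i$. Condition on all the independent variables except the smoothed variables of component $i$ that are internal to a block, as in Lemma~\ref{lem:block}.

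Consider a block $J\subseteq Y$. The homogeneous multilinear polynomials of degree $r$ on $\R^J$ form a space of dimension $N_0=\binom{b^5}{r}\ge(8b^4)^r$. Impose two sets of linear conditions.
\begin{itemize}
\item $\varphi^{(j)}(\Sigma_j^{JU}u)\equiv0$ for every $j\ne i$. These are at most $k(\ell+1)^r\le(2b^4)^r\le N_0/16$ conditions.
\item The derivative of $\varphi$ along each column of $\Sigma_i^{JU}$ vanishes. These are at most $\ell\binom{b^5}{r-1}=N_0\,\ell r/(b^5-r+1)\le N_0/2$ conditions.
\end{itemize}
All the conditions are determined by the variables we conditioned on. So we can fix a nonzero solution $\varphi_J$, scaled to have largest coefficient of absolute value $1$.

The values $\varphi_J^{(i)}(0)$ for different blocks are conditionally independent. By Lemma~\ref{lem:block}, one of them has absolute value at least $(\rho/4r)^r$, except with probability $2^{-b}$. For that block, $\varphi_J/\varphi_J^{(i)}(0)$ satisfies (I1) and has $|\cdot|_1\le(n/\rho)^{O(r)}$.

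Now consider a block $J\subseteq U$. The homogeneous multilinear polynomials of degree $s$ on $\R^J$ form a space of dimension $\binom{b^2}{s}\ge b^s$. The vanishing conditions in (I2) are automatic unless $\nu$ is supported on $J$. So their number is at most
\[
k(b^2+1)^{3(r+1)}\le b^r\,b^{7(r+1)}<b^s.
\]
The same argument yields $\chi_i$, except with probability $2^{-b}$.

The total failure probability is at most $2k\,2^{-b}\le2^{-b/2}\le1/n$. All the polynomials are multilinear, so they work simultaneously for every choice of the diagonal entries.
\end{proof}

\section{Recovering Isolable Mixtures from Moments}

This section makes no assumption on how the parameters were generated.

\begin{theorem}\label{thm:alg}
There is an algorithm that, given $k,\ell,r,s,K,w$ and $\epsilon\in(0,1)$, learns any $w$-normalized $(\ell,r,s,K)$-isolable mixture to error $\epsilon$ with probability at least $0.9$. Its time and sample complexity are $(\Lambda/\epsilon)^{O(1)}$, where $\Lambda=n^{r+s}K/w$.
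\end{theorem}

Put $m=r+1$ and $D=s+m$. Let $P_D$ be the space of polynomials in $u$ of degree at most $D$, with the monomials as an orthonormal basis, and let $N=\dim P_D$. Call a quantity \emph{controlled} if it is at most $\Lambda^C$ for an absolute constant $C$. The numbers $k$, $N$, $D!$ and $|[f_j]_D|_1$ are controlled. So are the dimensions of all spaces below, and we may therefore change norms freely.

For $|\alpha|\le r$, let $g_\alpha=\partial_y^\alpha F|_{y=0}$. For a linear map $E:P_D\to P_D$, an operator $L$ and a series $g$, define
\[
\mathrm{Res}(E,L,g)=\big[\,E[Lg]_D-L\,E[g]_D\,\big]_{D-1}.
\]
Let $\cL(E)$ be the list of all $\mathrm{Res}(E,L,g_\alpha)$, where $|\alpha|\le r$ and $L$ is either $\partial_a$ or multiplication by $u_a$, for $a\in U$. We view $E$ as a vector in $\R^{N^2}$. Then $\cL$ is a linear map, and its matrix is an explicit linear function of the moments of order at most $D+r+1$.

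\begin{center}
\fbox{\parbox{0.94\textwidth}{
\textbf{Algorithm for learning an isolable mixture.}

\textbf{Input:} samples, the parameters in Theorem~\ref{thm:alg}, and $\tau=(\epsilon/\Lambda)^{C}$ for a large absolute constant $C$.
\begin{enumerate}
\item Estimate the moments of order at most $D+r+1$, and form $\widehat\cL$ and $[\widehat g_0]_D$.
\item Compute $Q=\tau^2(\tau^2I+\widehat\cL^\top\widehat\cL)^{-1}$. Read its columns as maps $E^1,\dots,E^{N^2}$ on $P_D$.
\item Form the order three tensor with fibers $\widehat T_{\cdot,t,t'}=E^tE^{t'}[\widehat g_0]_D$. Decompose it into $k$ rank-one terms, and read off estimates of the $[f_i]_D$.
\item Recover the weights, means and covariances by least squares against the estimates of $[u^\beta f_i]_D$, $|\beta|\le2$.
\end{enumerate}}}
\end{center}

\subsection{Solutions of the linear system}

When $i$ is fixed, write $\nabla_a=\partial_a-\mu_{i,a}-(\Sigma_i^{UU}u)_a$ for $a\in U$. These operators commute, and $\nabla_a(pf_i)=(\partial_ap)f_i$.

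\begin{lemma}\label{lem:dual}
For $i\in[k]$ and $|\beta|\le m$ there are linear functionals $\lambda_{i,\beta}$ on $P_D$, of controlled norm, such that
\[
\lambda_{i,\beta}\big([u^\nu f_j]_D\big)=\delta_{ij}\,\delta_{\beta\nu}\qquad(j\in[k],\ |\nu|\le m).
\]
In particular, the matrix with columns $[u^\nu f_j]_D$ has least singular value at least $\Lambda^{-O(1)}$.
\end{lemma}

\begin{proof}
Fix $i$ and define
\[
T_\beta=\sum_{|\nu|\le m-|\beta|}\frac{(-u)^\nu\,\nabla^{\beta+\nu}}{\beta!\,\nu!},
\qquad
\lambda_{i,\beta}(g)=\big(\chi_i(\partial_u)T_\beta g\big)(0).
\]
At most $s+m=D$ derivatives are applied to $g$, so $\lambda_{i,\beta}(g)$ depends only on $[g]_D$. On series truncated at degree at most $D$, each $\nabla_a$ multiplies $|\cdot|_1$ by at most $D+1+\ell$. The functional $g\mapsto(\chi_i(\partial_u)g)(0)$ is bounded by $s!\,K\,|[g]_s|_1$. Hence the norm of $\lambda_{i,\beta}$ is controlled.

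Let $p=\sum_\nu p_\nu u^\nu$ have degree at most $m$. Taylor's formula for $\partial^\beta p$, expanded at $u$ and evaluated at $0$, gives $T_\beta(pf_i)=p_\beta f_i$. By \eqref{eq:pair} and (I2), $\lambda_{i,\beta}(pf_i)=p_\beta$.

For $j\ne i$, the operator $\nabla_a$ sends $pf_j$ to $p'f_j$ with $\deg p'\le\deg p+1$. Thus $T_\beta(pf_j)=p''f_j$ with $\deg p''\le3m$. By \eqref{eq:pair} and (I2), $\lambda_{i,\beta}(pf_j)=0$.
\end{proof}

Let $c_i(E)$ be the constant coefficient of $E[f_i]_D$. This is a linear functional of $E$ with controlled norm.

\begin{lemma}\label{lem:complete}
There are maps $E_1,\dots,E_k$ of controlled norm with $\cL(E_i)=0$ and $c_j(E_i)=\delta_{ij}$.
\end{lemma}

\begin{proof}
Set $E_ig=\sum_{|\beta|\le m}\lambda_{i,\beta}(g)\,[u^\beta f_i]_D$. By Lemma~\ref{lem:dual}, $E_i[pf_j]_D=\delta_{ij}[pf_i]_D$ whenever $\deg p\le m$. Taking $p=1$ gives $c_j(E_i)=\delta_{ij}$.

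By \eqref{eq:restrict}, $g_\alpha=\sum_jp_jf_j$ with $\deg p_j\le r$. For $L=\partial_a$ or $L=u_a$ we have $L(p_jf_j)=p'_jf_j$ with $\deg p'_j\le m$. Up to degree $D-1$, both $E_i[Lg_\alpha]_D$ and $LE_i[g_\alpha]_D$ therefore agree with $p'_if_i$.
\end{proof}

\begin{lemma}\label{lem:sound}
For every linear map $E$ on $P_D$ and every $i$,
\[
\big\|E[f_i]_D-c_i(E)[f_i]_D\big\|\le\Lambda^{O(1)}\|\cL(E)\|.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:restrict} and (I1), $f_i$ is a linear combination of the $g_\alpha$ whose coefficients have absolute sum at most $K/w$. The residual is linear in $L$ and in $g$, and vanishes when $L$ is a scalar. Therefore
\[
\|\mathrm{Res}(E,\nabla_a,f_i)\|\le\Lambda^{O(1)}\|\cL(E)\|.
\]

Put $e=E[f_i]_D-c_i(E)[f_i]_D$. Since $\nabla_af_i=0$, the residual above equals $-[\nabla_ae]_{D-1}$. Multiply it by $u_a$, sum over $a$, and take the homogeneous part of degree $j$, for $1\le j\le D$. Writing $e_j$ for the homogeneous parts of $e$, Euler's identity gives
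\[
j\,e_j=\langle\mu_i^U,u\rangle\,e_{j-1}+(u^\top\Sigma_i^{UU}u)\,e_{j-2}+h_j,
\qquad|h_j|_1\le h:=\Lambda^{O(1)}\|\cL(E)\|.
\]
Here $e_{-1}=0$, and $e_0=0$ by the definition of $c_i$. Thus $|e_j|_1\le n|e_{j-1}|_1+n^2|e_{j-2}|_1+h$. By induction, $|e_j|_1\le(3n)^jh$, and $(3n)^D$ is controlled.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}

\paragraph{Estimating the moments.}
In a normalized mixture, a monomial of degree $q$ has second moment at most $(1+\sqrt{2q})^{2q}$. This is controlled for $q\le D+r+1$. By Chebyshev's inequality and a union bound, $(\Lambda/\tau)^{O(1)}$ samples suffice for the following to hold with probability $0.99$: we have $\|\widehat\cL-\cL\|\le\tau^2$, and every truncated series used by the algorithm is estimated within $\tau^2$. Assume this from now on.

\paragraph{The regularized solutions.}
The matrix $Q$ is symmetric and $\|Q\|\le1$. On a right singular vector of $\widehat\cL$ with singular value $\sigma\ge0$, it acts as $\tau^2/(\tau^2+\sigma^2)$. Since $2\sigma\tau\le\tau^2+\sigma^2$,
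\[
\|\widehat\cL Q\|\le\frac\tau2,
\qquad
\|(I-Q)E\|\le\frac{\|\widehat\cL E\|}{2\tau}\quad\text{for all }E\in\R^{N^2}.
\]
The first bound gives $\|\cL(E^t)\|\le2\tau$. Each $E^t$ has Frobenius norm at most $1$. Applying Lemma~\ref{lem:sound} twice to $g_0=\sum_iw_if_i$, we obtain
\begin{equation}\label{eq:tensor}
\Big\|\widehat T-\sum_{i=1}^kw_i[f_i]_D\otimes z_i\otimes z_i\Big\|_F\le\Lambda^{O(1)}\tau,
\qquad z_i:=\big(c_i(E^t)\big)_{t\le N^2}.
\end{equation}

The second bound and Lemma~\ref{lem:complete} give $\|QE_j-E_j\|\le\Lambda^{O(1)}\tau$. Hence
\[
\langle z_i,E_j\rangle=c_i(QE_j)=\delta_{ij}\pm\Lambda^{O(1)}\tau.
\]
The $E_j$ have controlled norm. So for $C$ large, the matrix $[z_1\cdots z_k]$ has least singular value at least $\Lambda^{-O(1)}$. The same holds for the matrix with columns $w_i[f_i]_D$, by Lemma~\ref{lem:dual}. Both matrices have controlled norm.

\paragraph{Decomposing the tensor.}
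Let $\epsilon'=(\epsilon/\Lambda)^{C'}$ for a large constant $C'$, and take $C$ large in terms of $C'$. By \eqref{eq:tensor} and Lemma~\ref{lem:jennrich}, with probability $0.99$ we recover each term $R_i=w_i[f_i]_D\otimes z_i\otimes z_i$ within $\epsilon'$.

The slice of $R_i$ at the constant monomial is $S_i=w_iz_iz_i^\top$, and $\|S_i\|_F\ge\Lambda^{-O(1)}$. Contracting the last two modes of $R_i$ with $S_i/\|S_i\|_F^2$ gives $[f_i]_D$. Doing this with the estimate of $R_i$ recovers $[f_i]_D$ within $\Lambda^{O(1)}\epsilon'$.

\paragraph{Recovering all coordinates.}
For $a,b\in[n]$, consider the three series $F$, $\partial_aF$ and $\partial_a\partial_bF$ at $y=0$. Each has the form $\sum_jp_jf_j$ with $\deg p_j\le2\le m$. The constant terms $p_j(0)$ are, respectively,
\[
w_j,\qquad w_j\mu_{j,a},\qquad w_j(\Sigma_{j,ab}+\mu_{j,a}\mu_{j,b}).
\]
We know the truncations of these series within $\tau^2$. We know the matrix with columns $[u^\beta f_j]_D$, $|\beta|\le2$, within $\Lambda^{O(1)}\epsilon'$, and its least singular value is at least $\Lambda^{-O(1)}$ by Lemma~\ref{lem:dual}. Least squares therefore recovers the $p_j$ within $\Lambda^{O(1)}\epsilon'$.

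The labeling of the components is the same for all $a,b$, because the same matrix is used throughout. Dividing by the estimated weights gives every parameter within $\epsilon$, if $C'$ is large enough. All the steps take time $(\Lambda/\epsilon)^{O(1)}$. \qed

\section{Application: Learning Smoothed Mixtures of General Gaussians}

\begin{theorem}\label{thm:main}
Assume hypothesis (a) or (b) of Theorem~\ref{thm:iso}. There is an algorithm for which the following holds with probability at least $1-1/n$ over the perturbation. If the resulting mixture is $w$-normalized, the algorithm learns it to error $\epsilon$, with probability at least $0.9$, using time and samples
\[
\Big(\frac n\rho\Big)^{O(1+\log k/\log n)}\poly\Big(\frac1w,\frac1\epsilon\Big).
\]
For $\rho\ge n^{-O(1)}$ this is $\poly(n,k,1/w,1/\epsilon)$. In case (a) the exponents depend on $\gamma$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:alg} with the parameters from Theorem~\ref{thm:iso}. Then $\Lambda=(n/\rho)^{O(\kappa)}/w$, and $n^\kappa=nk$.
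\end{proof}

Normalization only fixes the scale. For example, if the unperturbed means have entries at most $1/2$ in absolute value and receive Gaussian noise with $\rho\le1/n$, all their entries stay in $[-1,1]$ except with probability $2kn\,e^{-n^2/8}$. Parameters bounded by $\poly(n)$ can be rescaled, which changes $\rho$ and $\epsilon$ by $\poly(n)$ factors.

If $k\le n^C$, then $\kappa\le C+1$. This gives the answer to Question~\ref{q:main}, for every $\rho$.

\begin{corollary}
For every constant $C$ and all sufficiently large $n$, normalized mixtures of $k\le n^C$ Gaussians in model (E) are learnable, with the probabilities in Theorem~\ref{thm:main}, in time $\poly(n,1/\rho,1/w,1/\epsilon)$. This includes the model of \cite{GHK15}, with or without the restriction to zero means.
\end{corollary}

\subsection{The dimension threshold for mean smoothing}

Hypothesis (a) covers $n\ge(\log k)^{1+\delta}$ for every fixed $\delta>0$ and large $n$. We now show that $\delta$ cannot tend to zero. Low dimension was identified as an obstacle in \cite{ABGRV14}. Our proof adapts the pigeonhole argument on moments of Regev and Vijayaraghavan \cite{RV17}.

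\begin{theorem}\label{thm:lower}
Let $k\to\infty$ with $\log k\le n\le(\log k)^{1+o(1)}$. Take $w_i=1/k$, $\Sigma_i=I$, and independent means $\mu_i\sim\cN(0,n^{-2}I)$. For every constant $C\ge1$, any procedure using $N=\lceil k^C\rceil$ samples learns this mixture to error $n^{-2}$ with probability $o(1)$.
\end{theorem}

\begin{proof}
Call a tuple of means \emph{good} if all $\|\mu_i\|\le1$. By a Chernoff bound, the tuple is good except with probability $k\,2^{n/2}e^{-n^2/4}=o(1)$. For a good tuple put $m_\alpha=\frac1k\sum_i\mu_i^\alpha\in[-1,1]$.

The density of the mixture relative to $\cN(0,I)$ has Hermite expansion $\sum_\alpha m_\alpha\mathrm{He}_\alpha/\alpha!$. So two good tuples give mixtures whose total variation distance is at most
\[
\frac12\Big(\sum_\alpha\frac{(m_\alpha-m'_\alpha)^2}{\alpha!}\Big)^{1/2}.
\]
The terms with $|\alpha|=j$ sum to $\|\frac1k\sum_i\mu_i^{\otimes j}-\frac1k\sum_i(\mu'_i)^{\otimes j}\|_F^2/j!\le4/j!$.

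Let $t$ be the least integer with $t!\ge(Nk)^2$, so that $t=\Theta(\log k/\log\log k)$. Let $\eta=e^{-n}/(Nk)$. Divide the good tuples into classes by rounding each $m_\alpha$, $|\alpha|\le t$, down to a multiple of $\eta$. Two mixtures in the same class are at distance at most
\[
\tfrac12\big(\eta^2e^n+8/t!\big)^{1/2}\le\frac{2}{Nk}.
\]
Since $n/t=(\log k)^{o(1)}$, the number $B$ of classes satisfies
\[
\log B\le\binom{n+t}{t}\log\frac3\eta\le\big(e(1+n/t)\big)^t\log\frac3\eta=k^{o(1)}.
\]

Give the procedure samples from a fixed representative of the class of the true tuple, in place of the true samples. This changes its success probability by at most $2/k$.

Now fix any output list of $k$ means. The probability that $\mu_i$ is within $n^{-2}$, in every coordinate, of some vector on the list is at most $k\,n^{-n}\le1/2$. By independence, the list is correct with probability at most $2^{-k}$. The output distribution depends only on the class. Summing over the classes bounds the success probability by $o(1)+2/k+B\,2^{-k}=o(1)$.
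\end{proof}

We have not optimized the exponent $6$ in model (E). We do not know whether it can also be reduced to $1+\delta$.

\appendix
\section{Auxiliary Lemmas}

The first lemma is standard, and we include its short proof.

\begin{lemma}\label{lem:multi}
Let $p$ be a multilinear polynomial of degree $q\ge1$ in independent variables with densities at most $1/\rho$. Suppose that some monomial of degree $q$ has coefficient $c$. Then for every $\eta>0$,
\[
\Pr\big[\,|p|<|c|\,\eta^q\,\big]\le2q\eta/\rho.
\]
\end{lemma}

\begin{proof}
Say the monomial is $x_1\cdots x_q$. Put $p_j=\partial_1\cdots\partial_jp$, so that $p_0=p$ and $p_q=c$. We can write $p_{j-1}=x_jp_j+p'_j$, where neither $p_j$ nor $p'_j$ involves $x_j$. Conditioning on the other variables gives $\Pr[|p_{j-1}|<\eta|p_j|]\le2\eta/\rho$. Take a union bound over $j\in[q]$.
\end{proof}

The second is the robust analysis of Jennrich's algorithm, in the special case where all three factor matrices are well conditioned.

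\begin{lemma}[\cite{BCMV14}, Theorem 2.3; see also \cite{GVX14}]\label{lem:jennrich}
There are an absolute constant $C_1$ and a randomized algorithm with the following property. Let $T=\sum_{i=1}^ka_i\otimes b_i\otimes c_i$ have dimensions at most $\Gamma$, where $\Gamma\ge2$. Suppose that all $k$ singular values of each of the three factor matrices lie in $[1/\Gamma,\Gamma]$. Given $k$, $\epsilon\in(0,1)$ and a tensor $\widehat T$ with $\|\widehat T-T\|_F\le(\epsilon/\Gamma)^{C_1}$, the algorithm runs in time $\poly(\Gamma/\epsilon)$. With probability at least $0.99$, it returns the $k$ terms $a_i\otimes b_i\otimes c_i$, in some order, each within $\epsilon$ in Frobenius norm.
\end{lemma}

\end{document}
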